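\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,stmaryrd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\res}{\mathop{\mathrm{res}}}
\newcommand{\set}[1]{\llbracket #1\rrbracket}
\newcommand{\md}[1]{\langle #1\rangle}

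\title[Remodeling for formal toric Calabi--Yau threefolds]
{Remodeling for formal toric Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that topological recursion computes the open and closed Gromov--Witten invariants of every smooth formal toric Calabi--Yau threefold in all genera. This extends the remodeling theorem from planar toric diagrams to arbitrary ones. It covers the doubly periodic diagrams introduced in 2003 by Hollowood, Iqbal, and Vafa, whose mirror curves lie in abelian surfaces.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The remodeling conjecture of Mari\~no and Bouchard--Klemm--Mari\~no--Pasquetti \cite{Mar,BKMP} asserts that the Gromov--Witten invariants of a toric Calabi--Yau threefold are produced by topological recursion on its mirror curve. It was proved by Eynard and Orantin \cite{EO15} and, including orbifolds, by Fang, Liu, and Zong \cite{FLZ}. Recent work allows several branes \cite{FLYZ} and treats a non-toric quotient orbifold \cite{FLM}. On the Gromov--Witten side, however, the toric diagram does not have to be planar. Hollowood, Iqbal, and Vafa \cite{HIV} drew it on a cylinder or on a torus and proposed mirror curves for the resulting threefolds. In the second case these are theta divisors in abelian surfaces. Li, Liu, Liu, and Zhou \cite{LLLZ} then attached a formal toric Calabi--Yau threefold to an abstract decorated trivalent graph. The B-model of a mirror curve is expected to be topological recursion in this generality as well \cite{DV}. For periodic diagrams the mirror curves have been derived from disc counts \cite{KL}, but as far as we know the all-genus statement has not been proved for any non-planar diagram. Here we prove it for all diagrams at once.

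One step of the method has a parallel in a different subject. In their proof of the Borot--Eynard conjecture on KP integrability \cite{ABDKS}, Alexandrov, Bychkov, Dunin-Barkowski, Kazarian, and Shadrin join a spectral curve of positive genus to a solved case by a path of spectral curves that are defined only near the ramification points. They use the fact that a sum over graphs built from the differentials of topological recursion responds to such a deformation by the same residue formula as the differentials themselves. We use this residue formula in comparing topological recursion with the sum over graphs given by virtual localization. Our solved case is a disjoint union of three-punctured spheres.

\subsection{Notation}
The following conventions are in force everywhere.
\begin{itemize}
\item We put $\set n=\{1,\dots,n\}$ and write $z_I$ for the collection of the $z_j$ with $j\in I$.
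\item A pair $(g,n)$ is \emph{stable} if $2g-2+n>0$. The value $n=0$ is allowed.
\item On $\oM_{g,n}$ we put $\Lambda_g(w)=w^g-\lambda_1w^{g-1}+\dots+(-1)^g\lambda_g$.
\item For $p,p'\in\C^2$ the determinant is denoted by $p\wedge p'$. For $p=(k,l)\in\Z^2$ and $Q\in\C^*$ we put $Q^p=(Q^k,Q^l)\in(\C^*)^2$.
\item Sums over repeated indices are written as matrix products, for instance $LT=\sum_iL_iT_i$ and $T\cB T=\sum_{i,j}T_i\cB_{ij}T_j$.
\end{itemize}

\subsection{Gromov--Witten invariants of a web}\label{sec:GW}
Our graphs may have legs, and a leg counts as a half-edge.

\begin{definition}
A \emph{web} is a finite connected trivalent graph $\Gamma$ with a vector $p_h\in\Z^2$ on every half-edge $h$. The three vectors at a vertex add up to zero, any two of them form a basis of $\Z^2$, and $p_{\bar h}=-p_h$ for every edge $e=\{h,\bar h\}$.
\end{definition}

We write $h\in v$ if $h$ is attached to the vertex $v$. The two other half-edges at $v$ are denoted by $h^+$ and $h^-$, where $p_h\wedge p_{h^\pm}=\pm1$. For an edge $\{h,\bar h\}$ define the integer $n_h=-n_{\bar h}$ by
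\begin{equation}\label{eq:nh}
p_{h^+}+p_{\bar h^+}=n_hp_h .
\end{equation}
A web defines a smooth formal toric Calabi--Yau threefold $Y_\Gamma$ in the sense of \cite{LLLZ}. It carries an action of a two-dimensional torus. Each vertex gives a fixed point with tangent weights $p_h$, and each edge gives a rational curve with normal bundle $\mathcal O(n_h-1)\oplus\mathcal O(-n_h-1)$. The degree of a stable map over this curve is recorded by a variable $Q_e$.

A \emph{framing} is a pair of linear forms $w,u$ on $\C^2$ such that $w(p)u(p')-w(p')u(p)=p\wedge p'$. We assume that it is \emph{generic}, which means that $w$ is injective on $\Z^2$. Put
\begin{equation}
w_h=w(p_h),\qquad u_h=u(p_h),\qquad \alpha_h=\frac{w_{h^+}}{w_h},\qquad \varepsilon_v=\prod_{h\in v}w_h .
\end{equation}
A \emph{mode} at $v$ is a pair $i=(h,d)$ with $h\in v$ and $d\in\Z_{>0}$. To a mode we attach the numbers
\begin{equation}
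s_i=\frac d{w_h},\qquad \varphi_i=\frac1{w_h^2}\,\frac{\prod_{k=1}^{d-1}(d\alpha_h+k)}{(d-1)!} .
\end{equation}
For modes $i_1,\dots,i_n$ at $v$ consider the triple Hodge integral
\begin{equation}\label{eq:H}
H^v_g(i_{\set n})=\varepsilon_v^{\,n-1}\prod_{j=1}^n\varphi_{i_j}
\int_{\oM_{g,n}}\frac{\prod_{h\in v}\Lambda_g(w_h)}{\prod_{j=1}^n(1-s_{i_j}\psi_j)} .
\end{equation}
For $g=0$ and $n\ge3$ the integral equals $(\sum_js_{i_j})^{n-3}$, and we use this expression also for $n=1,2$. For $n=0$ and $g\le1$ we put $H^v_g=0$.

A \emph{graph over $\Gamma$} is a connected graph $G$ with $n$ numbered leaves and the following decorations. Each vertex of $G$ has a genus and lies over a vertex $v$ of $\Gamma$, and the half-edges and leaves attached to it carry modes at $v$. The two halves of an edge of $G$ carry modes $(h,d)$ and $(\bar h,d)$ for some edge $e=\{h,\bar h\}$ of $\Gamma$. The genus of $G$ is $b_1(G)$ plus the sum of the genera of its vertices.

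\begin{definition}
The \emph{Gromov--Witten amplitudes} of $\Gamma$ are the formal power series
\begin{equation}\label{eq:F}
F_g(i_{\set n};Q)=\sum_G\frac1{|\mathrm{Aut}\,G|}\prod_{\text{vertices}}H\ \prod_{\text{edges}}d\,\bigl((-1)^{n_h}Q_e\bigr)^d .
\end{equation}
The sum runs over the graphs of genus $g$ over $\Gamma$ whose $j$-th leaf carries $i_j$. At each vertex, $H$ is the integral \eqref{eq:H} for its genus and its modes.
\end{definition}

For $n=0$ this is the virtual localization formula for the genus $g$ potential $F_g(Q)$ of $Y_\Gamma$, see Lemma~\ref{lem:loc}. For $n\ge1$ it is, up to the sign conventions for discs, the usual definition of equivariant open invariants by localization \cite{DF,FL}. The $j$-th boundary circle winds $d_j$ times around a brane on the leg or edge that contains $h_j$.

\subsection{Topological recursion}
The input of topological recursion \cite{EO07} is a Riemann surface, two differentials $dx$ and $dy$, and a symmetric bidifferential $B$ whose only pole is a double pole on the diagonal with biresidue $1$. We assume that $dx$ has finitely many zeros $a$, that they are simple, and that $dy$ is holomorphic and nonzero at each of them. Let $\sigma$ be the local involution at $a$ that preserves $x$. Put $\omega_{0,2}=B$, and for stable $(g,n+1)$ put
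\begin{align}\label{eq:TR}
\omega_{g,n+1}(z_0,z_{\set n})=\sum_a\res_{z=a}\,&\frac{\int_{\sigma z}^zB(z_0,\cdot)}{2(y(z)-y(\sigma z))\,dx(z)}
\Bigl(\omega_{g-1,n+2}(z,\sigma z,z_{\set n})\\ \notag
&+\sum_{\substack{g_1+g_2=g\\ I\sqcup J=\set n}}\omega_{g_1,|I|+1}(z,z_I)\,\omega_{g_2,|J|+1}(\sigma z,z_J)\Bigr),
\end{align}
where the terms that would involve $\omega_{0,1}$ are left out. The free energies are
\begin{equation}\label{eq:Fg}
\omega_{g,0}=\frac1{2-2g}\sum_a\res_{z=a}\omega_{g,1}(z)\int^zy\,dx,\qquad g\ge2 .
\end{equation}
The stable differentials are symmetric. They have poles only at the zeros of $dx$, they have no residues, and they satisfy the projection property
\begin{equation}\label{eq:proj}
\omega_{g,n+1}(z_0,z_{\set n})=\sum_a\res_{z=a}\omega_{g,n+1}(z,z_{\set n})\int^zB(\cdot,z_0).
\end{equation}
Their principal parts, and the free energies, depend only on the germs of $x$, $y$, and $B$ at the zeros of $dx$.

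\subsection{Mirror curves}
A general web has no Newton polygon, so its mirror curve cannot be given by an equation. Instead we take \emph{any} smooth curve close to the stable curve with dual graph $\Gamma$, and we prescribe the periods of $dx$ and $dy$ over the vanishing cycles in terms of the vectors $p_h$. The number of moduli of such a curve is the number of edges of $\Gamma$. Our results are the following.
\begin{itemize}
\item Periods of $y\,dx$ define local coordinates $Q_e$ on this moduli space (Theorem~\ref{thm:map}).
\item In these coordinates topological recursion gives all the open amplitudes \eqref{eq:F} and the closed ones of genus $g\ge2$ (Theorem~\ref{thm:main}). The closed amplitudes of genus $0$ and $1$ are given by separate formulas (Theorem~\ref{thm:01}).
\item For a web on a torus, the homological relations between the $Q_e$ force the mirror curve to map to an abelian surface (Corollary~\ref{cor:periodic}).
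\item The free energies of a curve of genus two with two holomorphic differentials are explicit Siegel modular forms (Corollary~\ref{cor:siegel}).
\end{itemize}

\begin{remark}
For the diagram of a toric threefold, with the homological relations imposed on the $Q_e$, we recover the smooth case of \cite{EO15,FLZ,FLYZ}. We do not treat orbifolds. The only case of remodeling that enters the proof is that of $\C^3$, and no genus zero mirror theorem is used.
\end{remark}

\begin{remark}
Several ingredients have a history. That gluing topological vertices should correspond to sewing pairs of pants is the picture of \cite{AKMV,ADKMV}. Localization graphs are compared with the graphs of topological recursion in \cite{EO15,FLZ}, and the use of the string equation to resum localization graphs goes back to Givental \cite{Giv}. A deformation of $y$ and $B$ at fixed $x$ is applied to conifold degenerations in \cite{CCFZ}.
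\end{remark}

\section{Necessary facts about deformations, pairs of pants, and sewing}

\subsection{Deformation formulas}
Let $\xi_1,\dots,\xi_n$ be holomorphic functions on a neighborhood of the set of zeros of $dx$. For stable $(g,n)$ put
\begin{equation}
\omega_{g,n}[\xi_{\set n}]=\Bigl(\prod_{j=1}^n\sum_a\res_{z_j=a}\xi_j(z_j)\Bigr)\omega_{g,n}(z_{\set n}).
\end{equation}
For unstable $(g,n)$ this symbol is zero by definition. It involves finitely many Taylor coefficients of the $\xi_j$ and does not involve their constant terms.

\begin{proposition}\label{prop:var}
Let $(g,n)$ be stable and keep $x$ fixed. Let $f(z)$ and $b(z,z')=b(z',z)$ be holomorphic near the zeros of $dx$. The derivative along the deformation $y+\epsilon f$ of $y$ is
\begin{equation}\label{eq:vary}
\partial_\epsilon\,\omega_{g,n}[\xi_{\set n}]=\omega_{g,n+1}\bigl[\xi_{\set n},\textstyle\int f\,dx\bigr].
\end{equation}
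The derivative along the deformation $B+\epsilon\,d_zd_{z'}b$ of $B$ is
\begin{equation}\label{eq:varB}
\partial_\epsilon\,\omega_{g,n}[\xi_{\set n}]=\frac12\Bigl(\omega_{g-1,n+2}[\xi_{\set n},\cdot,\cdot]
+\sum_{\substack{g_1+g_2=g\\ I\sqcup J=\set n}}\omega_{g_1,|I|+1}[\xi_I,\cdot]\,\omega_{g_2,|J|+1}[\xi_J,\cdot]\Bigr)[b].
\end{equation}
\end{proposition}

These are local forms of the variational formulas of \cite{EO07}. Equation~\eqref{eq:vary} is the $dy$-deformation used in \cite{ABDKSrat,ABDKS}. For $n\ge1$ both equations can be read off from the expansion in stable graphs of \cite{Eyn14,DOSS}, in which $y$ enters through a shift of times and the regular part of $B$ enters through the edges. For all $n\geq0$, with the opposite sign of $y$, see \cite[Propositions 3.1 and 3.2]{CCFZ}.

The case $n=0$ also follows directly from the case $n=1$. Differentiate \eqref{eq:Fg} and apply the dilaton equation $\omega_{g,n+1}[\xi_{\set n},\int y\,dx]=(2-2g-n)\,\omega_{g,n}[\xi_{\set n}]$. The resulting factor is $1+(1-2g)$ in \eqref{eq:vary}. It is $2-2g$ for the first term of \eqref{eq:varB}, and $(1-2g_1)+(1-2g_2)$ for the other terms. Each of these cancels the denominator of \eqref{eq:Fg}.

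\subsection{The pair of pants}\label{sec:pants}
For each vertex $v$ take a sphere $S_v$ with three points $o_h$, $h\in v$. Let $dx$ and $dy_v$ be the differentials on $S_v$ with simple poles at these points and residues $-w_h$ and $-u_h$. Let $B_v$ be the Bergman kernel of $S_v$, and let $\omega^v_{g,n}$ be the output of topological recursion.

Fix $h\in v$ and use the coordinate $z$ in which $(o_h,o_{h^+},o_{h^-})=(0,1,\infty)$. Then $\chi_h=z(1-z)^{\alpha_h}$ is a local coordinate at $o_h$, and
\begin{equation}\label{eq:pants}
dx=-w_h\frac{d\chi_h}{\chi_h},\qquad w_h\,dy_v-u_h\,dx=-d\log(1-z).
\end{equation}
The only zero $a_v$ of $dx$ is $z=-w_h/w_{h^-}$. A direct computation gives
\begin{equation}\label{eq:norm}
\res_{a_v}\frac{(dy_v)^2}{dx}=\frac{y_v'(a_v)^2}{x''(a_v)}=-\frac1{\varepsilon_v}.
\end{equation}
Put $D=-d/dx$ and $\varphi=Dy_v$. The function $\varphi$ is rational, with one simple pole at $a_v$. For $i=(h,d)$ we have $D\chi_h^d=s_i\chi_h^d$, and Lagrange inversion gives
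\begin{equation}\label{eq:lagrange}
-\frac{\log(1-z)}{w_h}=\sum_{d\ge1}\frac{\varphi_i}{s_i}\chi_h^d,\qquad
\varphi=-\frac{u_h}{w_h}+\sum_{d\ge1}\varphi_i\chi_h^d .
\end{equation}

\begin{proposition}[\cite{Chen,Zhou,Eyn11}]\label{prop:C3}
For stable $(g,n)$ with $n\ge1$ we have
\begin{equation}\label{eq:C3}
\omega^v_{g,n}=(-1)^{g-1}\varepsilon_v^{\,n-1}\sum_{k_1,\dots,k_n\ge0}\int_{\oM_{g,n}}\prod_{h\in v}\Lambda_g(w_h)\prod_{j=1}^n\psi_j^{k_j}\ \prod_{j=1}^nd(D^{k_j}\varphi)(z_j).
\end{equation}
\end{proposition}

This is remodeling for $\C^3$, written in the sign convention \eqref{eq:TR}. It is usually stated for weights $(1,\alpha,-1-\alpha)$. The general case follows because both sides are rational in $\alpha$ and are unchanged by $y\mapsto y+kx$ and by $(x,y)\mapsto(kx,y/k)$.

Fix $\rho>0$ such that the sets $|\chi_h|\le3\rho$ are disjoint coordinate discs that do not contain the points $a_v$. Let $\gamma_h$ be the circle $|\chi_h|=2\rho$, oriented counterclockwise. The \emph{modes} of a differential $\eta$ defined near $\gamma_h$ are
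\begin{equation}
\md\eta_i=\frac1{2\pi\ii\,d}\oint_{\gamma_h}\chi_h^{-d}\eta,\qquad i=(h,d).
\end{equation}
Thus $\md\eta_i$ is the coefficient of $\chi_h^d$ in a primitive of $\eta$. Modes of a multidifferential are taken in each variable. If two arguments of a Bergman kernel run over the same circle, we change one radius slightly. The term $d\chi\,d\chi'/(\chi-\chi')^2$ then contributes zero, whichever radius is larger.

Near $\gamma_h$ we put $\omega^v_{0,1}=-\log(1-z)\,dx/w_h$. By \eqref{eq:pants} this is $y_v\,dx$ with the logarithmic and constant terms of $y_v$ removed.

\begin{lemma}\label{lem:vertex}
For all $(g,n)\ne(0,0),(1,0)$ we have $\md{\omega^v_{g,n}}_{i_{\set n}}=(-1)^{g-1}H^v_g(i_{\set n})$. Moreover,
\begin{equation}\label{eq:pairy}
\res_{a_v}\,y_v\,d(D^k\varphi)=-\frac{\delta_{k,0}}{\varepsilon_v},\qquad k\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
The left hand side of \eqref{eq:pairy} equals $-\res_{a_v}D^k\varphi\,dy_v$. For $k=0$ this is \eqref{eq:norm}. For $k\ge1$ the function $D^k\varphi$ vanishes at the three points $o_h$, so $a_v$ is the only pole and the residue is zero.

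For stable $(g,n)$ with $n\ge1$ the first claim follows from \eqref{eq:lagrange} and \eqref{eq:C3}. For $(0,1)$, Equation~\eqref{eq:lagrange} gives $\md{\omega^v_{0,1}}_i=-\varphi_i/s_i^2$, as required.

For $(0,2)$ we note that $D+\frac1{x''(a_v)(z-a_v)}\partial_z$ is an affine vector field, which preserves $B_v=d_1d_2\log(z_1-z_2)$. By \eqref{eq:norm}, the Lie derivative $(D_1+D_2)B_v$ is therefore $-\varepsilon_v\,d\varphi(z_1)\,d\varphi(z_2)$. Taking modes gives $(s_i+s_j)\md{B_v}_{i,j}=-\varepsilon_v\varphi_i\varphi_j$, and $s_i+s_j\ne0$ because the framing is generic.

For $n=0$, integration by parts and \eqref{eq:pairy} give $\res_{a_v}d(D^k\varphi)\int y_v\,dx=-\delta_{k,1}/\varepsilon_v$. The claim follows from \eqref{eq:Fg}, since the push-forward of $\psi_1$ from $\oM_{g,1}$ to $\oM_g$ is $2g-2$.
\end{proof}

For a mode $i=(h,d)$ at $v$, let $\beta_i$ be the differential on $S_v$ whose only pole is at $o_h$, with principal part $\chi_h^{-d-1}d\chi_h$. Let $\theta_i$ be a primitive of $\beta_i$. We extend both by zero to the other spheres. Outside $\gamma_h$ we have $\beta_i(z)=\md{B_v(z,\cdot)}_i$. Hence the matrix $\cB_{ij}=\md{\beta_i}_j$ is symmetric. It equals $\md{B_v}_{i,j}$ if both modes are at $v$, and it vanishes if they are at different vertices. By the residue theorem,
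\begin{equation}\label{eq:theta}
\md\eta_i=\res_{a_v}\theta_i\,\eta
\end{equation}
for every differential $\eta$ on $S_v$ whose only pole is $a_v$.

\subsection{Sewing}\label{sec:sewing}
Take a small $t_e\ne0$ for each edge $e=\{h,\bar h\}$. Remove the discs $|\chi_h|\le|t_e|/\rho$ and $|\chi_{\bar h}|\le|t_e|/\rho$, and identify what is left of the two discs of radius $\rho$ by
\begin{equation}
\chi_h\chi_{\bar h}=t_e .
\end{equation}
The result is a compact curve $\Sigma_t$ of genus $b_1(\Gamma)$, with a marked point for each leg. We call the annulus between $\gamma_h$ and $\gamma_{\bar h}$ the \emph{neck} of $e$. Allowing $t_e=0$, we obtain the Kuranishi family of the stable curve $\Sigma_0$ with dual graph $\Gamma$ \cite[Chapter XI]{ACG}. In particular, every pointed curve close to $\Sigma_0$ occurs in this family.

Define a symmetric matrix $P=P(t)$ whose only nonzero entries are
\begin{equation}
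P_{(h,d),(\bar h,d)}=-d\,t_e^d .
\end{equation}
Suppose that a holomorphic differential $\eta$ is given on each side of a neck, and let $N_{(h,d)}$ be its Laurent coefficient at $\chi_h^{-d-1}d\chi_h$. Since $d(\chi_{\bar h}^d)=-d\,t_e^d\chi_h^{-d-1}d\chi_h$, the two sides agree if and only if their periods over $\gamma_h$ and $\gamma_{\bar h}$ are opposite and
\begin{equation}\label{eq:match}
N=P\md\eta
\end{equation}
holds for the modes on $h$ and $\bar h$. Solving this equation gives the classical sewing formula, cf.~\cite{Yam,HN}.

\begin{lemma}\label{lem:sew}
For $t$ in a small polydisc the series $R=P+P\cB P+P\cB P\cB P+\cdots$ converges. Let $\eta$ be a meromorphic differential on $\bigsqcup_vS_v$. Suppose that, for every edge, its only singularities in the closed discs of radius $\rho$ are at most simple poles at $o_h$ and $o_{\bar h}$ with opposite residues. Then
\begin{equation}\label{eq:sew}
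\eta+\sum_i(R\md\eta)_i\,\beta_i
\end{equation}
is a meromorphic differential on $\Sigma_t$ that depends holomorphically on $t$. Here the modes of $\eta$ are computed on the circles of radius $\rho$.
\end{lemma}

\begin{proof}
Only the modes on edges are involved. Use the norm $\|A\|=\sup d\rho^d|A_{(h,d)}|$. Cauchy's estimates give $\|\md\eta\|<\infty$ and $|\cB_{(h,d),(h',d')}|\le C\rho^{-d-d'}/(dd')$. We also have $|(PA)_{(h,d)}|\le(|t_e|/\rho)^d\|A\|$. Hence the operator norm of $\cB P$ tends to zero with $t$, and $A=(1-\cB P)^{-1}\md\eta$ exists and is holomorphic in $t$. The bound on $N=PA=R\md\eta$ shows that \eqref{eq:sew} converges outside the removed discs. Its modes are $\md\eta+\cB N=A$, so \eqref{eq:match} holds. The $\beta_i$ have no periods.
\end{proof}

The circles $\gamma_h$ span a Lagrangian sublattice of $H_1(\Sigma_t,\Z)$, which we take as the lattice of $\fA$ cycles. Let $B^0$ be equal to $B_v$ on $S_v\times S_v$ and to zero on the products of different spheres. Applying Lemma~\ref{lem:sew} to $B^0(\cdot,z')$, we find the Bergman kernel of $\Sigma_t$ normalized on the $\fA$ cycles. Outside the discs of radius $\rho$ it is
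\begin{equation}\label{eq:Bt}
B=B^0+d_zd_{z'}b,\qquad b(z,z')=\sum_{i,j}R_{ij}\,\theta_i(z)\theta_j(z').
\end{equation}

\section{Basic constructions and properties}

This section contains the definitions and the statements. All proofs are in Section~\ref{sec:proofs}.

\subsection{Definition of the mirror curve}
Let $\Sigma=\Sigma_t$ be a smooth curve close to $\Sigma_0$.

\begin{definition}
Let $\varpi$ be the $\C^2$-valued differential on $\Sigma$ that has at most simple poles at the marked points, has no other poles, and satisfies
\begin{equation}
\oint_{\gamma_h}\varpi=-2\pi\ii\,p_h\qquad\text{for all }h .
\end{equation}
The \emph{mirror curve} of $\Gamma$ is $\Sigma$ together with $dx=w(\varpi)$, $dy=u(\varpi)$, and the Bergman kernel $B$ normalized on the circles $\gamma_h$.
\end{definition}

The differential $\varpi$ is unique, because its residues and $\fA$ periods are prescribed. We construct it in Section~\ref{sec:proofmap}. From now on $\omega_{g,n}$ denotes the output of topological recursion for the mirror curve.

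\subsection{The mirror map}
The differential $p_h\wedge\varpi=w_h\,dy-u_h\,dx$ has zero period over $\gamma_h$. Near $\gamma_h$ it has a unique primitive $m_h$ such that
\begin{equation}\label{eq:mh}
dm_h=p_h\wedge\varpi,\qquad \oint_{\gamma_h}m_h\,dx=0 .
\end{equation}
The periods of $dm_h$ over $\gamma_{h^\pm}$ lie in $2\pi\ii\,\Z$. Hence $M_h=e^{m_h}$ extends to a single-valued function on the part of $\Sigma$ that comes from $S_v$, $h\in v$. Near $\gamma_h$ we put $\omega_{0,1}=m_h\,dx/w_h$.

\begin{definition}
The \emph{closed} and \emph{open mirror maps} are
\begin{equation}\label{eq:mirror}
Q_e=\frac{M_{h^+}M_{\bar h^+}}{(-M_h)^{n_h}},\qquad X_h=M_{h^+}\,e^{-\alpha_hm_h}.
\end{equation}
\end{definition}

By \eqref{eq:nh}, the function $Q_e$ is constant on the neck of $e$. Since $\oint_{\gamma_h}m_h\,dm_h=0$, neither $m_h$ nor $Q_e$ depends on the framing.

\begin{theorem}\label{thm:map}
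There are holomorphic functions $c_v(t)$ with $c_v(0)=0$ such that, for $h\in v$ and $\bar h\in\bar v$,
\begin{equation}\label{eq:Qt}
X_h=e^{-c_v/w_h}\chi_h,\qquad Q_e=(-1)^{n_h}\,t_e\,e^{(c_{\bar v}-c_v)/w_h}.
\end{equation}
In particular, the $Q_e$ are local coordinates at $t=0$. If a loop $C$ in $\Sigma$ crosses necks by leaving vertices through the half-edges $h_1,\dots,h_k$, which belong to the edges $e_1,\dots,e_k$, then
\begin{equation}\label{eq:hol}
\exp\oint_C\varpi=\prod_{j=1}^kQ_{e_j}^{-p_{h_j}}\in(\C^*)^2 .
\end{equation}
\end{theorem}

\begin{remark}
For a curve in $(\C^*)^2$, the numbers $-\log|Q_e|$ are the lattice lengths of the edges of the Passare--Rullg{\aa}rd spine of its amoeba \cite{PR}.
\end{remark}

\subsection{Remodeling}
The following is our main result.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be any web, with any generic framing. Under the mirror map \eqref{eq:mirror} we have
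\begin{equation}\label{eq:closed}
\omega_{g,0}=(-1)^{g-1}F_g(Q),\qquad g\ge2 .
\end{equation}
For all $g\ge0$, $n\ge1$, and all modes $i_j=(h_j,d_j)$ we have
\begin{equation}\label{eq:open}
\Bigl(\prod_{j=1}^n\frac1{2\pi\ii\,d_j}\oint_{z_j\in\gamma_{h_j}}X_{h_j}(z_j)^{-d_j}\Bigr)\omega_{g,n}(z_{\set n})=(-1)^{g-1}F_g(i_{\set n};Q).
\end{equation}
The series on the right hand sides converge in a polydisc that does not depend on $g$, $n$, or the modes.
\end{theorem}

\begin{remark}
If $h$ is a leg, then $X_h$ is a local coordinate at a marked point, and \eqref{eq:open} is the familiar statement about Taylor coefficients and outer branes. If $h$ belongs to an edge, it is a statement about Laurent coefficients and inner branes.
\end{remark}

The two remaining closed amplitudes are given by the next theorem.

\begin{theorem}\label{thm:01}
For every edge $e=\{h,\bar h\}$ we have
\begin{equation}\label{eq:F0}
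Q_e\frac{\partial F_0}{\partial Q_e}=-\frac1{4\pi\ii}\oint_{\gamma_h}m_h^2\,d\log M_{h^+}.
\end{equation}
In genus one we have
\begin{equation}\label{eq:F1}
F_1=-\frac12\log\det(1-P\cB)-\frac1{24}\sum_v\Bigl(\log\frac{dy}{dy_v}(a_v)+\sum_{h\in v}\frac{c_v}{w_h}\Bigr).
\end{equation}
\end{theorem}

\begin{remark}
The resolved conifold has one edge, with $n_h=0$. In this case $V=M_{h^+}$ is a global coordinate on $\Sigma$ and $M_h=(1-Q/V)/(1-V)$. The right hand side of \eqref{eq:F0} is $\mathrm{Li}_2(Q)$, in agreement with $F_0=\mathrm{Li}_3(Q)$.
\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{Graphical formulas}
We first check that \eqref{eq:F} has the stated geometric meaning.

\begin{lemma}\label{lem:loc}
The series $F_g(Q)$ is the genus $g$ Gromov--Witten potential of $Y_\Gamma$, with the constant maps left out for $g\le1$.
\end{lemma}

\begin{proof}
Virtual localization \cite{GP}, in the explicit form given in \cite{Liu}, writes the potential as a sum over graphs $G$ over $\Gamma$, divided by $|\mathrm{Aut}\,G|$. The weight of a vertex is $H^v_g(i_{\set n})\prod_js_{i_j}/\varphi_{i_j}$, including the unstable cases. The weight of an edge with modes $i=(h,d)$ and $\bar\imath=(\bar h,d)$ is
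\begin{equation}\label{eq:edge}
\frac{Q_e^d}{d}\cdot\frac{(-1)^ds_i^{2d}}{(d!)^2}\cdot\prod_{(\alpha,k)}s_i^{dk+1}\frac{\mathbf\Gamma(d\alpha-dk)}{\mathbf\Gamma(d\alpha+1)} .
\end{equation}
Here $\mathbf\Gamma$ is Euler's function. The product runs over the two summands of the normal bundle, of degree $k$ and of weight $\alpha w_h$ at the vertex of $h$. So $(\alpha,k)$ takes the values $(\alpha_h,n_h-1)$ and $(-1-\alpha_h,-n_h-1)$.

By \eqref{eq:nh} we have $\alpha_{\bar h}=\alpha_h-n_h$. The reflection formula turns the product of the Euler functions into
\begin{equation*}
\frac{\mathbf\Gamma(d\alpha_{\bar h}+d)\,\mathbf\Gamma(-d\alpha_{\bar h})}{\mathbf\Gamma(d\alpha_h+1)\,\mathbf\Gamma(1-d-d\alpha_h)}
=(-1)^{d-1+dn_h}\prod_{k=1}^{d-1}(d\alpha_h+k)(d\alpha_{\bar h}+k).
\end{equation*}
Thus \eqref{eq:edge} equals $-((-1)^{n_h}Q_e)^dw_h^2\varphi_i\varphi_{\bar\imath}/d$. Multiplying by $s_is_{\bar\imath}/(\varphi_i\varphi_{\bar\imath})$ we get the edge weight of \eqref{eq:F}.
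\end{proof}

Introduce a variable $T_i$ for each mode, and put
\begin{equation}
Z_\Gamma(T)=\exp\sum_{g,n}\frac{(-1)^{g-1}\hbar^{2g-2+n}}{n!}\sum_{i_1,\dots,i_n}F_g(i_{\set n};Q)\,T_{i_1}\cdots T_{i_n}.
\end{equation}
Define $Z_v(T)$ by the same formula with $H^v_g$ in place of $F_g$. For a graph of genus $g$, the number $g-1$ is the number of edges plus the sum of $g'-1$ over the vertex genera $g'$. Hence Wick's theorem turns \eqref{eq:F} into
\begin{equation}\label{eq:wick}
Z_\Gamma=\exp\Bigl(\frac12\,\partial_TP(\widetilde Q)\,\partial_T\Bigr)\prod_vZ_v,\qquad \widetilde Q_e=(-1)^{n_h}Q_e .
\end{equation}

All identities between generating functions below hold in the ring $\C((\hbar))[[t,T]]$. Modulo any power of the ideal $(t)$, our operators differentiate finitely many times in finitely many variables. We use the following Gaussian identity, valid for any vector $J$ and any series $\mathcal G$:
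\begin{align}\label{eq:gauss}
e^{\frac12\partial P\partial}\Bigl(e^{JT+\frac12T\cB T}\mathcal G(T)\Bigr)
={}&\det(1-P\cB)^{-1/2}\,e^{JT+\frac12T\cB T+\frac12(J+\cB T)R(J+\cB T)}\\ \notag
&\times\bigl(e^{\frac12\partial R\partial}\mathcal G\bigr)\bigl(T+R(J+\cB T)\bigr).
\end{align}
It is obtained by completing the square. In terms of graphs it sums the chains of bivalent vertices: the open chains give $R$ and the closed ones give the determinant.

\subsection{Proof of the formulas for the mirror map}\label{sec:proofmap}
By \eqref{eq:pants} and $w_{\bar h}=-w_h$, the differentials $dx$ on the spheres agree on the necks. So they define a differential on $\Sigma_t$ with no correction terms, and its zeros are exactly the points $a_v$. This is the reason for sewing in the coordinates $\chi_h$.

Lemma~\ref{lem:sew}, applied to the differentials $dy_v$, gives a differential $dy$ on $\Sigma_t$. On the part that comes from $S_v$ it has the form
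\begin{equation}\label{eq:f}
dy=dy_v+df_v,
\end{equation}
where $f_v$ is single-valued and holomorphic, also at the marked points. The differentials $dx$ and $dy$ have the required periods, so they are the components of $\varpi$.

Put $\bar f_h=\frac1{2\pi\ii}\oint_{\gamma_h}f_v\,d\chi_h/\chi_h$. Cauchy's theorem for $f_v\,dx$ gives $\sum_{h\in v}w_h\bar f_h=0$. The triples $(w_h)$ and $(u_h)$ form a basis of the space of triples with zero sum. Hence there is a unique choice of the additive constant in $f_v$ and of a number $c_v$ such that
\begin{equation}\label{eq:c}
w_h\bar f_h=c_vu_h\qquad\text{for all }h\in v .
\end{equation}
Both $f_v$ and $c_v$ are holomorphic in $t$ and vanish at $t=0$.

Use the coordinate $z$ of Section~\ref{sec:pants}. Equations~\eqref{eq:pants}, \eqref{eq:mh}, and \eqref{eq:c} give
\begin{equation}\label{eq:mexplicit}
m_h=-\log(1-z)+w_hf_v-u_hc_v .
\end{equation}
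The corresponding coordinates for $h^+$ and $h^-$ are $(z-1)/z$ and $1/(1-z)$. Therefore
\begin{equation}\label{eq:M}
M_h=\frac{e^{w_hf_v-u_hc_v}}{1-z},\qquad M_{h^+}=z\,e^{w_{h^+}f_v-u_{h^+}c_v},\qquad M_hM_{h^+}M_{h^-}=-1 .
\end{equation}
Since $u_{h^+}-\alpha_hu_h=1/w_h$, we get $X_h=e^{-c_v/w_h}\chi_h$. On the neck we have $m_{\bar h}=-m_h$, and $\alpha_h-\alpha_{\bar h}=n_h$. It follows that
\begin{equation}\label{eq:XX}
X_hX_{\bar h}=M_{h^+}M_{\bar h^+}M_h^{-n_h}=\widetilde Q_e .
\end{equation}
Together with $\chi_h\chi_{\bar h}=t_e$ this proves \eqref{eq:Qt}.

For $p\in\Z^2$ let $\kappa_p(\Psi)=\exp(p\wedge\log\Psi)$, which is a character of $(\C^*)^2$. By the last equality in \eqref{eq:M}, there is a unique $(\C^*)^2$-valued function $\Psi_v$ with $\kappa_{p_h}(\Psi_v)=-M_h$ for all $h\in v$. It satisfies $d\log\Psi_v=\varpi$. On the neck of $e$, Equations~\eqref{eq:nh} and \eqref{eq:mirror} give
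\begin{equation*}
\kappa_{p_h}(\Psi_v/\Psi_{\bar v})=1,\qquad \kappa_{p_{h^+}}(\Psi_v/\Psi_{\bar v})=Q_e .
\end{equation*}
Thus $\Psi_v=Q_e^{-p_h}\Psi_{\bar v}$. Continuing $\Psi_v$ along $C$ we obtain \eqref{eq:hol}, and Theorem~\ref{thm:map} is proved.

\medskip
We need one more consequence of \eqref{eq:c}. For a mode $i$ at $v$ put
\begin{equation}
L_i=\md{\omega^v_{0,1}+c_v\,dy_v}_i .
\end{equation}

\begin{lemma}\label{lem:shift}
On the part of $\Sigma_t$ that comes from $S_v$ we have
\begin{equation}\label{eq:shift}
f_v\,dx=c_v\,dy_v+\sum_i(RL)_i\,\beta_i .
\end{equation}
Moreover, $\md{\omega_{0,1}}=L+\cB RL$.
\end{lemma}

\begin{proof}
By \eqref{eq:c}, the differential $f_v\,dx-c_v\,dy_v$ has zero period over every $\gamma_h$. In particular it is regular at the marked points. Let $N$ be the vector of its negative Laurent coefficients, as in \eqref{eq:match}. After subtracting $\sum_iN_i\beta_i$ it extends holomorphically to all of $S_v$, so it equals $\sum_iN_i\beta_i$.

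By \eqref{eq:mexplicit} we have $\omega_{0,1}=\omega^v_{0,1}+f_v\,dx-\bar f_h\,dx$ near $\gamma_h$. Hence the negative Laurent coefficients of $\omega_{0,1}$ are again $N$, and $\md{\omega_{0,1}}=L+\cB N$. The two definitions of $\omega_{0,1}$ on a neck agree, because $m_h/w_h=m_{\bar h}/w_{\bar h}$. So \eqref{eq:match} gives $N=P\md{\omega_{0,1}}$. We conclude that $\md{\omega_{0,1}}=(1-\cB P)^{-1}L$ and $N=RL$.
\end{proof}

\subsection{Finite deformations}
For fixed $x$, collect the output of topological recursion for $(y,B)$ into the series
\begin{equation}
\cZ_{y,B}(\xi)=\exp\sum_{2g-2+n>0}\frac{\hbar^{2g-2+n}}{n!}\,\omega_{g,n}[\xi,\dots,\xi].
\end{equation}
Its coefficients are polynomials in the Taylor coefficients of $\xi$. A symmetric function $b(z,z')$ is a symmetric $2$-tensor on the space of germs $\xi$. We denote by $\partial_b$ the corresponding second order operator with constant coefficients.

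\begin{lemma}\label{lem:finite}
Let $f$ and $b$ be as in Proposition~\ref{prop:var}. Suppose that they depend holomorphically on $t$ and vanish at $t=0$. Then, as formal series in $t$,
\begin{equation}\label{eq:finite}
\cZ_{y+f,\,B+d_zd_{z'}b}(\xi)=\prod_a\Bigl(1+\frac{df}{dy}(a)\Bigr)^{1/24}\,
\bigl(e^{\frac12\partial_b}\cZ_{y,B}\bigr)\Bigl(\xi+\frac1\hbar\int f\,dx\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $\Phi=\int f\,dx$ and consider the path $y+\epsilon f$, $0\le\epsilon\le1$, with $B$ fixed. Along it, \eqref{eq:vary} reads
\begin{equation*}
\partial_\epsilon\log\cZ=\frac1\hbar\,\partial_\Phi\log\cZ-\frac12\,\omega_{0,3}[\xi,\xi,\Phi]-\omega_{1,1}[\Phi],
\end{equation*}
where $\partial_\Phi$ is the derivative in the direction $\Phi$.

Choose $\zeta$ with $x=x(a)+\zeta^2/2$. Then $\Phi=\mathrm{const}+f(a)\zeta^2/2+f'(a)\zeta^3/3+O(\zeta^4)$. The poles of $\omega_{0,3}$ are double, so the second term on the right vanishes. By \eqref{eq:TR}, the principal part of $\omega_{1,1}$ is $-d\zeta/(8(y+\epsilon f)'(a)\,\zeta^4)$ plus a multiple of $d\zeta/\zeta^2$. Hence
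\begin{equation*}
-\omega_{1,1}[\Phi]=\frac1{24}\,\partial_\epsilon\sum_a\log(y+\epsilon f)'(a).
\end{equation*}
Integration in $\epsilon$ proves the lemma for $b=0$.

Next follow the path $B+\epsilon\,d_zd_{z'}b$. Equation~\eqref{eq:varB} is the heat equation $\partial_\epsilon\cZ=\frac12\partial_b\cZ$, which produces the operator $e^{\frac12\partial_b}$. In both steps the solution is unique order by order in $t$, since $f$ and $b$ vanish at $t=0$.
\end{proof}

As in \cite{ABDKS}, the intermediate spectral curves in this proof only have to exist near the zeros of $dx$. This is what allows us to join a disjoint union of spheres to a connected curve of positive genus.

\subsection{The string equation}
Write $\cZ_v=\cZ_{y_v,B_v}$ and $\theta_T=\sum_iT_i\theta_i$. Let $e^{-cs}T$ be the vector with components $e^{-c_vs_i}T_i$, where $v$ is the vertex of the mode $i$.

\begin{lemma}\label{lem:string}
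We have
\begin{equation}\label{eq:string}
\prod_vZ_v(e^{-cs}T)=e^{-K}\,e^{\frac1\hbar LT+\frac12T\cB T}\prod_v\cZ_v\Bigl(\theta_T+\frac{c_v}\hbar\,y_v\Bigr),
\end{equation}
where
\begin{equation}
K=\sum_v\Bigl(\frac{c_v^3}{6\varepsilon_v\hbar^2}+\frac1{24}\sum_{h\in v}\frac{c_v}{w_h}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Fix $v$. Introduce an auxiliary mode $*$ with $s_*=0$ and $\varphi_*=-1/\varepsilon_v$, and allow it in \eqref{eq:H}. The Hodge classes are pulled back under the forgetful maps. So the string equation gives
\begin{equation*}
H^v_g(i_{\set n},\underbrace{*,\dots,*}_{k})=\Bigl(-\sum_{j=1}^ns_{i_j}\Bigr)^kH^v_g(i_{\set n})
\end{equation*}
for $n\ge1$ ordinary modes. In genus zero this is clear from the explicit value of the integral, and it holds also for $n=1,2$. Consequently, on the terms of $\log Z_v$ that contain an ordinary mode, the substitution $T\mapsto e^{-cs}T$ has the same effect as adding the variable $T_*=c_v/\hbar$.

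We now identify these terms. By \eqref{eq:C3}, \eqref{eq:pairy}, and \eqref{eq:theta}, in the stable range
\begin{equation*}
(-1)^{g-1}H^v_g(i_{\set n},*,\dots,*)=\omega^v_{g,n+k}[\theta_{i_1},\dots,\theta_{i_n},y_v,\dots,y_v].
\end{equation*}
By Lemma~\ref{lem:vertex} and \eqref{eq:lagrange}, the unstable terms are
\begin{equation*}
-H^v_0(i)=\md{\omega^v_{0,1}}_i,\qquad -H^v_0(i,j)=\cB_{ij},\qquad -H^v_0(i,*)=\varphi_i/s_i=\md{dy_v}_i .
\end{equation*}
They give the second factor on the right hand side of \eqref{eq:string}.

It remains to compare the terms that do not depend on $T$. The free energies agree by Lemma~\ref{lem:vertex}. In addition, $\log\cZ_v$ contains the stable terms with $k\ge1$ modes $*$ and no ordinary mode. Their integrands are pulled back from a smaller moduli space, and so they vanish, unless $(g,k)$ is $(0,3)$ or $(1,1)$. In these two cases $-H^v_0(*,*,*)=1/\varepsilon_v$ and $H^v_1(*)=\frac1{24}\sum_{h\in v}1/w_h$. The factor $e^{-K}$ cancels them.
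\end{proof}

\subsection{Proof of remodeling}
Substitute the mirror map $Q=Q(t)$ into \eqref{eq:wick} and rescale $T$ by $e^{-cs}$. By \eqref{eq:Qt}, for $i=(h,d)$ and $\bar\imath=(\bar h,d)$ we have $\widetilde Q_e^{\,d}\,e^{c_vs_i+c_{\bar v}s_{\bar\imath}}=t_e^d$. So the rescaling turns the localization propagator into the sewing propagator:
\begin{equation}
Z_\Gamma(e^{-cs}T)=e^{\frac12\partial_TP(t)\partial_T}\prod_vZ_v(e^{-cs}T).
\end{equation}
Insert \eqref{eq:string}, and apply \eqref{eq:gauss} with $J=L/\hbar$ and $\mathcal G(T)=\prod_v\cZ_v(\theta_T+c_vy_v/\hbar)$. We identify the factors of the result in turn.

By Lemma~\ref{lem:shift} and \eqref{eq:Bt}, the exponent in the first line of \eqref{eq:gauss} is
\begin{equation}
\frac{LRL}{2\hbar^2}+\frac1\hbar(L+\cB RL)T+\frac12T(\cB+\cB R\cB)T
=\frac{LRL}{2\hbar^2}+\frac1\hbar\md{\omega_{0,1}}T+\frac12T\md{B}T .
\end{equation}

Now consider the second line of \eqref{eq:gauss}. The product $\prod_v\cZ_v$ is the series $\cZ$ of the disjoint union of the spheres, with the kernel $B^0$. By the chain rule, the operator $\partial R\partial$ acts on it as $\partial_b$, with $b$ as in \eqref{eq:Bt}. After the shift of $T$, its argument near $a_v$ is
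\begin{equation}
\theta_{T+R\cB T}+\frac1\hbar\bigl(\theta_{RL}+c_vy_v\bigr)=\theta_{T+R\cB T}+\frac1\hbar\int f_v\,dx,
\end{equation}
where we used \eqref{eq:shift}. This is exactly the situation of Lemma~\ref{lem:finite}. By \eqref{eq:f} and \eqref{eq:Bt}, the deformed data $y_v+f_v$ and $B^0+d_zd_{z'}b$ are the germs of $y$ and $B$ of the mirror curve. Hence the second line of \eqref{eq:gauss} equals
\begin{equation}
\prod_v\Bigl(\frac{dy}{dy_v}(a_v)\Bigr)^{-1/24}\,\cZ_{y,B}(\theta_{T+R\cB T}).
\end{equation}

By \eqref{eq:Bt} we have $d\theta_{T+R\cB T}(z)=\sum_iT_i\md{B(z,\cdot)}_i$ near the points $a_v$. The projection property \eqref{eq:proj} on $\Sigma_t$ then shows that pairing a stable $\omega_{g,n}$ with $\theta_{T+R\cB T}$ in one variable is the same as applying $\sum_iT_i\md{\,\cdot\,}_i$ in that variable. Collecting all factors, we obtain
\begin{equation}\label{eq:final}
\log Z_\Gamma(e^{-cs}T)=\frac{C_0}{\hbar^2}+C_1+\sum_{(g,n)\ne(0,0),(1,0)}\frac{\hbar^{2g-2+n}}{n!}\sum_{i_1,\dots,i_n}\md{\omega_{g,n}}_{i_{\set n}}T_{i_1}\cdots T_{i_n}.
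\end{equation}
Here $C_0=\frac12LRL-\sum_vc_v^3/(6\varepsilon_v)$, and $C_1$ is the right hand side of \eqref{eq:F1}.

Compare coefficients in \eqref{eq:final} and use $X_h^{-d}=e^{c_vs_i}\chi_h^{-d}$. This gives \eqref{eq:closed} and \eqref{eq:open} as identities of Taylor series in $t$. Their left hand sides are holomorphic on any polydisc on which Lemma~\ref{lem:sew} applies and $dy(a_v)\ne0$ for all $v$. Since the $Q_e$ are local coordinates, the right hand sides converge on a common polydisc. Theorem~\ref{thm:main} is proved.

\subsection{Proof of the formulas in genus zero and one}
Equation~\eqref{eq:F1} is the coefficient of $\hbar^0T^0$ in \eqref{eq:final}.

In genus zero the graphs in \eqref{eq:F} are trees. The operator $Q_e\partial/\partial Q_e$ marks an edge over $e$ and multiplies its weight by its degree. Cutting the marked edge, we get
\begin{equation}\label{eq:cut}
Q_e\frac{\partial F_0}{\partial Q_e}=\sum_{d\ge1}d^2\,\widetilde Q_e^{\,d}\,F_0\bigl((h,d);Q\bigr)\,F_0\bigl((\bar h,d);Q\bigr).
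\end{equation}
On the neck write $m_h=\sum_{k\ne0}\mu_kX_h^k$. Since $\omega_{0,1}=-m_h\,dX_h/X_h$, Equation~\eqref{eq:open} gives $F_0((h,d);Q)=\mu_d/d$. Using $m_{\bar h}=-m_h$ and \eqref{eq:XX}, we get in the same way $F_0((\bar h,d);Q)=-\mu_{-d}\widetilde Q_e^{-d}/d$. Hence \eqref{eq:cut} equals
\begin{equation*}
-\sum_{d\ge1}\mu_d\mu_{-d}=-\frac1{4\pi\ii}\oint_{\gamma_h}m_h^2\,d\log X_h .
\end{equation*}
Finally, $d\log X_h=d\log M_{h^+}-\alpha_h\,dm_h$, and $m_h^2\,dm_h$ is exact. This proves \eqref{eq:F0} and Theorem~\ref{thm:01}.

\section{Back to the Hollowood--Iqbal--Vafa geometries}

We now compare our mirror curves with those of \cite{HIV}. Suppose that $\Gamma$ is drawn without crossings in $\R^2/\Pi$, where $\Pi$ is a lattice of rank $r\le2$, and that each half-edge $h$ is straight and leaves its vertex in the direction $p_h$. The case $r=0$ is the toric one, and $r=1,2$ give the compactified diagrams. A bounded face corresponds to a compact toric surface in the threefold. The homological relations between its boundary curves impose on the K\"ahler parameters the conditions
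\begin{equation}\label{eq:face}
\prod_jQ_{e_j}^{p_{h_j}}=1,
\end{equation}
where $h_1,h_2,\dots$ are the outgoing half-edges along the boundary of the face.

\begin{corollary}\label{cor:periodic}
Suppose that \eqref{eq:face} holds for all bounded faces. Then the monodromy of the multivalued map $\Psi=\exp\int\varpi$ to $(\C^*)^2$ is generated by $r$ translations of the form \eqref{eq:hol}. If $r=2$, the quotient of $(\C^*)^2$ by these translations is an abelian surface $A$, and $dx$, $dy$ are pulled back from invariant differentials under $\Psi\colon\Sigma\to A$.
\end{corollary}

\begin{proof}
By \eqref{eq:hol} the monodromy factors through $H_1(\Gamma,\Z)$. The kernel of the map $H_1(\Gamma,\Z)\to H_1(\R^2/\Pi,\Z)\cong\Z^r$ is generated by the boundaries of the bounded faces, and their monodromy is trivial by \eqref{eq:face}.

If $r=2$ there are no legs, so the components of $\varpi$ are linearly independent holomorphic differentials. Their periods therefore span $\C^2$ over $\R$. The group of periods is generated by $2\pi\ii\,\Z^2$ and two more vectors, so it is a lattice. The torus $A$ is a quotient of the Jacobian of $\Sigma$, hence an abelian surface.
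\end{proof}

In the other direction, the mirror curves of \cite{HIV,KL} are the quotients by translations of curves $\sum_{k,l}a_{k,l}\Psi_1^k\Psi_2^l=0$ in $(\C^*)^2$. For $r=2$ the left hand side is a theta function. In the large radius limit three monomials dominate near each vertex of $\Gamma$ and two along each edge. So these curves tend to $\Sigma_0$, with $\varpi=d\log\Psi$, cf.~\cite{Mik}. Theorems~\ref{thm:main} and \ref{thm:01} hold for every curve close to $\Sigma_0$. They therefore prove remodeling for these geometries in all genera.

\medskip
The smallest web on a torus has two vertices joined by three edges, with vectors $(1,0)$, $(0,1)$, $(-1,-1)$ at the first vertex. Its threefold is known as the local banana, and its mirror curve has genus two. In this case the Gromov--Witten side is known in closed form, so Theorem~\ref{thm:main} can be read as a computation in topological recursion.

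Let $\mathsf B_k$ be the Bernoulli numbers, and let $E_{2g}(q)$ be the Eisenstein series with constant term $1$. For $g\ge2$ define numbers $\mathsf c_g(k)$ by
\begin{equation}
E_{2g}(q)\,(\zeta-2+\zeta^{-1})\prod_{m\ge1}\frac{(1-q^m\zeta)^2(1-q^m\zeta^{-1})^2}{(1-q^m)^4}=\sum_{m,l}\mathsf c_g(4m-l^2)\,q^m\zeta^l .
\end{equation}
For a point $\Omega$ of the Siegel upper half-space of degree two, define $Q_1,Q_2,Q_3$ by
\begin{equation}\label{eq:Omega}
e^{2\pi\ii\Omega_{11}}=Q_1Q_3,\qquad e^{2\pi\ii\Omega_{22}}=Q_2Q_3,\qquad e^{2\pi\ii\Omega_{12}}=Q_3 .
\end{equation}
Put
\begin{equation}
\cS_g(\Omega)=\frac{\mathsf B_{2g-2}}{2g-2}+\sum_{d\in\Z_{\ge0}^3\setminus\{0\}}\mathsf c_g\bigl(4d_1d_2-(d_3-d_1-d_2)^2\bigr)\,\mathrm{Li}_{3-2g}\bigl(Q_1^{d_1}Q_2^{d_2}Q_3^{d_3}\bigr).
\end{equation}
We use two known facts. First, $\cS_g$ converges for small $Q_1,Q_2,Q_3$ and extends to a meromorphic Siegel modular form of weight $2g-2$, the Maass lift \cite[Theorem 14.3]{Bor}. Second, for the local banana and $g\ge2$,
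\begin{equation}\label{eq:bryan}
F_g(Q)=\frac{|\mathsf B_{2g}|}{2g\,(2g-2)!}\,\cS_g .
\end{equation}
Indeed, the Gromov--Witten series of a web is computed by the topological vertex \cite{LLLZ,MOOP}, and for this web the vertex sum and its genus expansion are evaluated in \cite{Bry} and its appendix. The compact banana manifold considered there contains twelve copies of the local banana, so its potentials are twelve times \eqref{eq:bryan}.

\begin{corollary}\label{cor:siegel}
Let $\Sigma$ be any smooth curve of genus two, with a choice of $\fA$ and $\fB$ cycles. Let $\eta_1,\eta_2$ be the normalized holomorphic differentials, $\Omega$ the period matrix, and $B$ the normalized Bergman kernel. Let $dx$ and $dy$ be holomorphic differentials such that $dx$ has simple zeros and $dx\wedge dy=(2\pi\ii)^2\,\eta_1\wedge\eta_2$ in $\bigwedge^2H^0(\Sigma,K_\Sigma)$. Then
\begin{equation}
\omega_{g,0}=\frac{\mathsf B_{2g}}{2g\,(2g-2)!}\,\cS_g(\Omega),\qquad g\ge2 .
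\end{equation}
\end{corollary}

\begin{proof}
Suppose first that $\Sigma$ is close to $\Sigma_0$. For $j=1,2$ let $\fA_j$ be the circle $\gamma_h$ on the $j$-th edge at the first vertex. Let $\fB_j$ leave this vertex through the $j$-th edge and return through the third one. Then $\varpi=-2\pi\ii\,(\eta_1,\eta_2)$, and \eqref{eq:hol} becomes \eqref{eq:Omega}. Since $\operatorname{Im}\Omega>0$ for small $Q$, these orientations are the correct ones. The pairs $(dx,dy)$ in the statement are exactly those given by framings. For a generic framing the claim now follows from \eqref{eq:closed}, \eqref{eq:bryan}, and $(-1)^{g-1}|\mathsf B_{2g}|=\mathsf B_{2g}$.

Keep the framing fixed and let $\Sigma$ vary in the Teichm\"uller space. The canonical system has no base points, so $dx$ and $dy$ have no common zeros. Hence $\omega_{g,0}$ is holomorphic outside the proper analytic subset where $dx$ has a double zero, and the identity extends by analytic continuation. Generic framings are dense and $\omega_{g,0}$ is continuous in the framing, which gives the general case.
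\end{proof}

\end{document}
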